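\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fe}{\mathfrak e}
\newcommand{\sA}{\mathsf A}
\newcommand{\sG}{\mathsf G}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sM}{\mathsf M}
\newcommand{\sm}{\mathsf m}
\newcommand{\kF}{k_{\mathrm F}}

\title{Phase Separation in the Three-Dimensional $t$--$J$ Model\\ at Small Exchange Coupling}
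\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $t$--$J$ model on the simple cubic lattice phase separates at low doping, for every sufficiently small fixed $J>0$. The ground state energy density is exactly affine in the hole density on an interval $[0,\delta_c]$ with $\delta_c\sim J^{3/5}$, and ground states segregate on arbitrarily large scales into hole-poor and hole-rich regions. This confirms, in three dimensions, a prediction of Visscher and of Emery, Kivelson and Lin. A bosonization of spin waves and a Berezin--Li--Yau inequality for spin textures give a positive surface tension. We then locate interfaces by adaptive weak measurements and remove them by gluing ground states. This gives a Peierls argument that needs neither a spectral gap nor an expansion.
\end{abstract}

\tableofcontents

\section{Introduction and Main Result}

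We consider electrons on the torus $\mathbb T_L=(\mathbb Z/L\mathbb Z)^3$, $L$ even, with at most one electron per site. Let $c_{x\sigma}$ be the annihilation operators compressed to this space, $\mathbf S_x$ the spin, $n_x$ the projection onto a \emph{hole} at $x$, and $N=\sum_xn_x$. The $t$--$J$ Hamiltonian with $t=1$ is
\begin{equation}
H=-\sum_{\langle xy\rangle,\sigma}\big(c^*_{x\sigma}c_{y\sigma}+\mathrm{h.c.}\big)-J\sum_{\langle xy\rangle}\Pi_{xy},\qquad \Pi_{xy}=\tfrac14(1-n_x)(1-n_y)-\mathbf S_x\cdot\mathbf S_y .
\end{equation}
Here $\Pi_{xy}$ projects onto a singlet. Let $E_L(N)$ be the lowest energy with $N$ holes. By the usual subadditivity argument, $E_L(N)/L^3$ converges to a convex function $e(\delta)$ as $L\to\infty$ with $N/L^3\to\delta$.

Two states compete at small $J$ and $\delta$. Without holes, $H$ is the Heisenberg antiferromagnet, and $e(0)=-\alpha J$ with a constant $\alpha\in[\frac32,3]$. If all spins are parallel, the holes are free spinless fermions with energy density $-6\delta+\frac35(6\pi^2)^{2/3}\delta^{5/3}+O(\delta^{7/3})$. To leading order, the best mixture of the two has Fermi momentum
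\begin{equation}\label{eq:kF}
\kF:=(15\pi^2\alpha J)^{1/5}.
\end{equation}
On this basis Visscher \cite{Vis} and Ioffe and Larkin \cite{IL} predicted phase separation in the strongly repulsive Hubbard model. Emery, Kivelson and Lin \cite{EKL} conjectured it for the $t$--$J$ model at small $J$, with emphasis on the square lattice; see also \cite{EBHA}. Comparing two trial states does not exclude stripes, bubbles or spin textures, and numerical studies have reached opposite conclusions \cite{PLR,HM,CEKO}. We prove the conjecture on the cubic lattice.

\begin{theorem}[Main result]\label{thm:main}
Let $\delta_c$ be the largest number such that $e$ is affine on $[0,\delta_c]$.
\begin{enumerate}
\item[(i)] There is $J_0>0$ such that $\delta_c>0$ for all $0<J<J_0$. As $J\to0$,
\[
\delta_c=(1+o(1))\frac{\kF^3}{6\pi^2},\qquad e'(0)=-6+(1+o(1))\kF^2 .
\]
\item[(ii)] For every $\epsilon>0$ and every sufficiently small $J$ there is $L_0$ with the following property. Let $\delta\le\delta_c$, and let $\Psi_L$, $L\in L_0\mathbb N$, be ground states with $N/L^3\to\delta$. If $N_{x,m}$ counts the holes in the cube of side $m$ at $x$, then
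\begin{gather*}
\limsup_{m\to\infty}\limsup_{L\to\infty}\frac1{L^3}\sum_x\big\langle\Psi_L,\dist\big(m^{-3}N_{x,m},\{0,\delta_c\}\big)\Psi_L\big\rangle\le\epsilon\delta_c ,\\
\limsup_{L\to\infty}\Big|\frac1{L^3}\sum_{\langle xy\rangle}\langle\Psi_L,\Pi_{xy}\Psi_L\rangle-\alpha\Big(1-\frac\delta{\delta_c}\Big)\Big|\le\epsilon .
\end{gather*}
\end{enumerate}
\end{theorem}

By (i), the hole density jumps from $0$ to $\delta_c$ at a critical chemical potential. By (ii), the segregation persists on all large scales at fixed $J$, and neighbouring spins are almost always parallel at $\delta=\delta_c$. An asymptotic formula for $e$ as $J\to0$ would imply neither (i) nor the segregation. Indeed, the energy of a pattern of large finite domains lies within the error of any such formula.

Segregation has been proved for the Falicov--Kimball model by Freericks, Lieb and Ueltschi \cite{FLU}, and in an approximate form for the strongly asymmetric Hubbard model by Ueltschi \cite{Uel}. In those models one species is static or nearly so, and there is no $SU(2)$ symmetry. At $J=0$, Nagaoka's theorem \cite{Nag,Tas} treats one hole; see \cite{Lie} for extensions and open problems. We know of no previous proof of phase separation for the present model at small $J$. We do not treat the square lattice or the Hubbard model, we do not prove that the hole-rich phase is exactly saturated, and our $J_0$ is not explicit.

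Several ideas are borrowed. Describing holes in a classical spin texture goes back to \cite{DW,DR}. The stiffness in Section~\ref{sec:cube} is the correlation factor of vacancy diffusion \cite{CH}. We use path comparison \cite{DS}, local exclusion \cite{LS}, spin coherent states \cite{Lie73}, and the Berezin--Li--Yau method \cite{Ber,LY,FLLS}. Localized number operators with slowly varying weights give volume-uniform bounds for Fermi gases in \cite{FPS,BLPS}, and they play the same role here.

Section~\ref{sec:perm} contains Poincar\'e inequalities for the hole motion. Section~\ref{sec:cube} bosonizes the spins in a small cube, and Section~\ref{sec:texture} treats fermions in a classical texture. These results are combined in Section~\ref{sec:local}. We glue states in Section~\ref{sec:glue} and prove Theorem~\ref{thm:main} in Section~\ref{sec:proof}. One explicit integral is estimated in Appendix~\ref{app}.

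\paragraph{Notation.} Put $\ell=1/\kF$, $\rho_0=1/(6\pi^2)$, $\kappa=1/(15\pi^2)$ and $\lambda=0.35$. Constants $C,c>0$ are universal unless they carry a subscript. We will use a length $R$, measured in units of $\ell$, and $\epsilon_R$ denotes quantities that vanish as $R\to\infty$. The symbol $o(1)$ refers to $J\to0$ and $L/\ell\to\infty$ with $R$ fixed. Thus $R$ is always chosen before $J$, and $J$ before $L$.

\section{Hole Motion as Permutations}\label{sec:perm}

\subsection{Algebraic Identities}

We apply the gauge transformation $c_x\mapsto(-1)^{x_1+x_2+x_3}c_x$ and write $h_x=(c^*_{x\uparrow},c^*_{x\downarrow})$ for the spinor that annihilates a hole. Products such as $h_x^*h_y$ include the sum over spin. For a permutation $\pi$ of the sites, let $\tau_\pi$ be $\operatorname{sgn}\pi$ times its second quantization. The transposition $\tau_{xy}$ equals $-1$ on two holes and $1-2\Pi_{xy}$ on two electrons. Set $T_{xx}=0$ and, for any $x\ne y$,
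\[
T_{xy}:=n_x+n_y-h_x^*h_y-h_y^*h_x=(n_x+n_y-n_xn_y)(1-\tau_{xy})\ge0 .
\]
Then $H=\sum_{\langle xy\rangle}(T_{xy}-J\Pi_{xy})-6N$.

For real $u$ put $h(u)=\sum u_xh_x$ and $n(u)=\sum u_xn_x$. We have $h_x^*h_x=2n_x$ and $\sum_\sigma\{h_{x\sigma},h^*_{y\sigma}\}=\delta_{xy}(1+n_x)$. Hence
\begin{equation}\label{eq:hh}
h(u)^*h(u)=n(u^2)+\Big(\sum_xu_x\Big)n(u)-\frac12\sum_{x,y}u_xu_yT_{xy}\le\|u\|_2^2+n(u^2).
\end{equation}
The matrix $E_w=(c^*_{w\sigma}c_{w\sigma'})$ satisfies $\langle v,E_wv\rangle=\|h_w^*v\|^2$ for spinors $v$ of vectors. Expanding the square gives $\|(h_w^*h_y-n_w)\Psi\|^2\le\langle T_{wy}\rangle$ for $y\neq w$. If $g$ is a probability vector, the inequality $\|h_w^*h(g)\Psi\|^2\ge2\re\langle h_w^*h(g)\rangle-\langle n_w\rangle$ and \eqref{eq:hh} give
\begin{equation}\label{eq:align}
h(g)^*(1-E_w)h(g)\le n(g^2)+\sum_yg_yT_{wy}.
\end{equation}

\subsection{Poincar\'e Inequalities}

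For a cube $B$ of side $b\ge3$, let $N_B$ be its hole number, $T_B$ the sum of $T_{xy}$ over its bonds, and $\bar E_B$ the average of $E_w$ over $B$. Let $\mathbf S_B$ be its total spin, with $\mathbf S_B^2=S_B(S_B+1)$. We put $M_B=|B|/2-S_B$. Note that $M_B\ge N_B/2$, and that $M_B$ increases with $B$.

\begin{lemma}[Poincar\'e inequalities]\label{lem:P}
For $x,y\in B$ we have $T_{xy}\le Cb\sum_QT_Q$, where $Q\subset B$ runs over the cubes of side $3$ that meet the coordinate path from $x$ to $y$. Moreover,
\begin{gather}
\sum_{x,y\in B}T_{xy}\le Cb^5T_B,\qquad\sum_{x,y,z\in B\text{ distinct}}n_x(1-\tau_{yz})\le Cb^8T_B,\label{eq:P1}\\
N_B\le1+Cb^2T_B,\qquad N_BM_B\le Cb^5T_B+N_B .\label{eq:P2}
\end{gather}
\end{lemma}

\begin{proof}
Put $\Delta(x,\pi)=\|n_{\pi x}\Psi-\tau_\pi n_x\Psi\|$. This is subadditive under composition of permutations, and $\langle T_{xy}\rangle\le\Delta(x,(xy))^2\le2\langle T_{xy}\rangle$.

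Suppose $T_Q\Psi=0$. Then $\Psi$ is invariant under moves of a hole inside $Q$ and vanishes when two holes are adjacent. So $Q$ contains at most one hole. Moving it around a plaquette permutes three spins cyclically. Three spins $\frac12$ have no antisymmetric state, so these spins are symmetric. Any two adjacent spins can be approached without being moved, so all spins in $Q$ are symmetric. Thus $\Delta(x,\pi)=0$ whenever $x\in Q$ and $\pi$ permutes $Q$. By finite dimensionality, $\Delta(x,\pi)^2\le C\langle T_Q\rangle$ for all $\Psi$.

The transposition $(xy)$ is a product of $O(b)$ such local permutations. Move the hole next to $y$, carry the content of $y$ back to $x$ together with the hole, and move the hole to $y$. This proves the first claim. Each $Q$ meets $O(b^4)$ paths, which gives the first bound in \eqref{eq:P1}. The second follows from $(yz)=(zx)(yz)(xy)$, where every factor moves the hole.

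For \eqref{eq:P2}, use \eqref{eq:hh} with $u=|B|^{-1/2}1_B$. This gives the first bound, and the second one when $N_B\ge2$. If $N_B=1$ and $M=M_B-\frac12$, then $\sum_{y<z}\Pi_{yz}=M(|B|-M)\ge M|B|/2$, and \eqref{eq:P1} applies.
\end{proof}

\subsection{Rescaled Densities}

In integrals we measure lengths in units of $\ell$, so that $\int=\ell^{-3}\sum_x$. Define
\[
t_x=\frac{\ell^5}2\sum_{y\sim x}T_{xy},\qquad\nu_x=\ell^3n_x,\qquad a_x=\frac{\ell^5J}2\sum_{y\sim x}\Pi_{xy},\qquad\fe_x=t_x-\mu\nu_x+\kappa_L-a_x ,
\]
where $\kappa_L=-\ell^5E_L(0)/L^3=\kappa+o(1)$. Then $0\le a_x\le C$, and
\[
\cE_\mu:=\int\fe=\ell^2\big(H+6N-E_L(0)\big)-\mu N .
\]
For every function $w\ge0$,
\begin{equation}\label{eq:AF}
\int w\,(\kappa_L-a)\ge-C\ell^{-1}\int|\nabla w| .
\end{equation}
It suffices to check this for indicator functions. Given a state on a set, fill its holes with arbitrary spins and paste it into the translation-invariant Heisenberg ground state. The result cannot have energy below $E_L(0)$, which is \eqref{eq:AF}.

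Fix a nonzero even function $\vartheta_1\in C_c^\infty(\RR^3)$. Let $\varrho_1$ be the probability density proportional to $\vartheta_1^2*e^{-|\cdot|}$, and let $\varrho_R(x)=R^{-3}\varrho_1(x/R)$. Then $\varrho_1\asymp e^{-|x|}$ and $\varrho_R(x+y)\le e^{|y|/R}\varrho_R(x)$. On the torus we periodize $\varrho_R$ and normalize it. We write $\hat O_y=\int\varrho_R(x-y)O_x\,dx$ for the localized version of a density $O$.

We will use the IMS formula in the following form. If $\chi_i$ are real functions of the hole configuration with $\sum\chi_i^2=1$, then $\sum_i\chi_iT_{xy}\chi_i-T_{xy}$ is at most $C(n_x+n_y)$ times the sum of the squared changes of the $\chi_i$ under a hop across $xy$. Such a hop changes $\hat\nu_{y'}$ by at most $C\varrho_R(x-y')/(R\ell)$.

\section{Bosonization in a Small Cube}\label{sec:cube}

Let $0\le g\in C_c^\infty((0,1)^3)$ with $\int g=1$. Let $g_B$ be the probability vector obtained by sampling $g$ on $B$, and put $\Xi_j=h(\nabla_jg_B)$, where $\nabla_j$ is the lattice derivative. Given $M_0$, define
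\begin{gather*}
\sG_B=1(N_B=0,\ M_B\le M_0),\qquad\sG_B^+=1(N_B=1,\ M_B\le M_0+1),\\
\cK_B=\sum_j\Xi_j^*\sG_B(1-\lambda+\lambda\bar E_B)\Xi_j,\qquad\cR_B=b^{-3}T_B(1-\sG_B^+)+b^{-8}N_BM_B .
\end{gather*}

\begin{proposition}[Kinetic energy in a cube]\label{prop:cube}
Given $g$, $M_0$ and $\epsilon>0$, for all large $b$,
\begin{align}
\cK_B+c\,\cR_B&\le(\|g\|_2^2+\epsilon)\,b^{-3}T_B+C_gb^{-8}N_B,\label{eq:I}\\
\textstyle\sum_j\Xi_j^*\Xi_j&\le(\|g\|_2^2+\epsilon)\,b^{-3}T_B+C_g\cR_B .\label{eq:II}
\end{align}
The constants $c$ and $C_g$ do not depend on $M_0$.
\end{proposition}

\begin{proof}
All these operators commute with $N_B$ and $\mathbf S_B$. By \eqref{eq:hh} and Lemma~\ref{lem:P},
\begin{equation}\label{eq:crude}
\textstyle\sum_j\Xi_j^*\Xi_j+\cR_B\le C_g(b^{-3}T_B+b^{-8}N_B),
\end{equation}
with a universal constant for the term $\cR_B$. Since $\cK_B$ vanishes on the kernel of $\sG_B^+$, both claims hold there.

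It remains to consider normalized highest weight vectors with one hole and a fixed number $M$ of down spins, along a sequence $b\to\infty$. Write $\Psi(x,Y)$ for the amplitude with the hole at $x$ and the down spins on $Y$. Permutations act on these amplitudes without signs. Let $\bar\Psi(Y)$ be the average over $x\notin Y$, and put $\mathcal T=b^5\langle T_B\rangle$. Split $\mathcal T=\mathcal T_{\rm near}+\mathcal T_{\rm far}$ according to whether the moving hole is within a distance $d_0$ of $Y$. The constant $d_0$ is fixed below.

\smallskip\noindent\underline{Hole gradient.} By \eqref{eq:P1}, $\|\Psi-\bar\Psi\|^2\le Cb^{-3}\mathcal T$. Applying \eqref{eq:P1} also on subcubes of side about $\sqrt b$, and comparing averages, we get
\begin{equation}\label{eq:max}
\sum_Y\max_{x\notin Y}|\Psi(x,Y)-\bar\Psi(Y)|^2\le Cb^{-4}\mathcal T .
\end{equation}
We have $(\Xi_{j\uparrow}\Psi)(Y)=\sum_{x\notin Y}\nabla_jg_B(x)\Psi(x,Y)$. Subtract $\bar\Psi(Y)$, set $g_B$ to zero near $Y$, and sum by parts. The cutoff changes $\nabla_jg_B$ by $O(b^{-3})$ on boundedly many sites. So \eqref{eq:max} and Cauchy--Schwarz give
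\begin{equation}\label{eq:up}
b^8\sum_j\|\Xi_{j\uparrow}\Psi\|^2\le\|g\|_2^2\,\mathcal T_{\rm far}+o(1+\mathcal T)\qquad(b\to\infty).
\end{equation}
Also, $(\Xi_{j\downarrow}\Psi)(Y)=\sum_{x\in Y}\nabla_jg_B(x)\Psi(x,Y\setminus x)$, so $b^8\|\Xi_{j\downarrow}\Psi\|^2\le C_g(M+1)$. This proves \eqref{eq:II}. It also proves \eqref{eq:I} when $\mathcal T\to\infty$, so we now assume that $\mathcal T$ is bounded.

\smallskip\noindent\underline{Bosonic limit.} Regard $b^{3/2}\bar\Psi$ as a symmetric step function on $[0,1]^{3M}$, with the norm of $\ell^2(\{Y\})$. Apply the second bound of \eqref{eq:P1} on subcubes of side $\theta b$, and use \eqref{eq:max}. The sum over subcubes of their complete-graph exclusion Dirichlet forms, normalized to have gap one, is then $O(\theta^2)+o(1)$. Hence our function is within $O(\theta)+o(1)$ of its symmetrization inside the subcubes.

So a subsequence converges in $L^2$ to a normalized bosonic wave function $\Theta$. The highest weight condition gives $\int\Theta\,dy_1=0$. Therefore $\mathcal D:=\sum_i\|\nabla_i\Theta\|^2\ge\pi^2M$. Moreover, $b^4\Xi_{j\downarrow}\Psi$ converges, up to sign, to $\mathsf b^*(\partial_jg)\Theta$, where $\mathsf b^*$ is the bosonic creation operator. The commutation relations and an integration by parts give
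\begin{equation}\label{eq:down}
\lim b^8\sum_j\|\Xi_{j\downarrow}\Psi\|^2\le\|g\|_2^2\,\mathcal D+\|\nabla g\|_2^2 .
\end{equation}

\smallskip\noindent\underline{Stiffness.} In the network $\mathbb Z^3$ of unit resistors, the resistance between $\mathbf e_j$ and $-\mathbf e_j$ is $0.41968\ldots$ \cite{GB}. By antisymmetry, removing the origin subtracts $\frac12$ from the conductance, which leaves the resistance $0.5311\ldots$. So there is a finitely supported unit flow from $-\mathbf e_j$ to $\mathbf e_j$ in $\mathbb Z^3\setminus\{0\}$ with energy at most $0.532$. We symmetrize it under reflections. The three flows are then orthogonal, and we let $d_0$ exceed their range.

Fix all down spins but one, located at $y$, and write $F(x,y)$ for $\Psi$. Put $w_j(y)=F(y-\mathbf e_j,y)$. Then
\[
\nabla_jw_j(y)=\big[F(y,y+\mathbf e_j)-F(y+\mathbf e_j,y)\big]+\big[F(y+\mathbf e_j,y)-F(y-\mathbf e_j,y)\big].
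\]
The first bracket is one hop. The second is the pairing of $\nabla_xF$ with the flow. Hence $\sum_j|\nabla_jw_j(y)|^2$ is at most $1.532$ times the energy of the hops involved.

Sum this over all $y$ farther than $3d_0$ from $\partial B$ and from the other down spins. No hop is used twice. By \eqref{eq:max}, $w_j$ has the same limit as $\bar\Psi$. The diagonals have codimension three, so lower semicontinuity gives $\liminf\mathcal T_{\rm near}\ge0.652\,\mathcal D$.

On the vectors at hand, $\bar E_B=\operatorname{diag}(1,0)+o(1)$. Since $1-\lambda=0.65$, the bounds \eqref{eq:up} and \eqref{eq:down} prove \eqref{eq:I}, with $0.002\,\pi^2M$ to spare for the term $c\,\cR_B$.
\end{proof}

We fix a sequence of profiles $g$ with $\|g\|_2\to1$. Let $M_0\le\log\ell$ tend to infinity with $\ell$, and let $b$ be an odd integer closest to $\ell^{2/5}M_0^{1/10}$. If $M_0$ grows slowly enough, Proposition~\ref{prop:cube} eventually applies to each $g$ and $\epsilon$. Note that
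\begin{equation}\label{eq:b}
\ell^2\ll b^5\ll M_0\ell^2,\qquad b\le\ell^{9/20}.
\end{equation}
Let $B_x$ be the cube of side $b$ centred at $x$. Put $g_x=g_{B_x}$ and $r_x=\ell^5\cR_{B_x}$.

\section{Fermions in a Classical Spin Texture}\label{sec:texture}

Let $\Omega\subset\RR^3$ be measurable. Let $P(x)$ be a rank-one projection on $\mathbb C^2$ for $x\in\Omega$, and zero elsewhere. Let $0\le\gamma=P\gamma P\le1$ on $L^2(\RR^3;\mathbb C^2)$. We write $\gamma(x,y)=\langle\psi(y),\psi(x)\rangle$ with a spinor $\psi$ of Hilbert space valued functions, assumed to be in $H^1_{\rm loc}$. Put
\[
\rho=|\psi|^2,\qquad\mathsf k=(1-\lambda)|\nabla\psi|^2+\lambda|P\nabla\psi|^2,\qquad[f]=\int\varrho_Rf,\qquad p=[1_\Omega].
\]

\begin{proposition}[Berezin--Li--Yau bound with surface tension]\label{prop:BLY}
Suppose $[\mathsf k+\rho]<\infty$. For each fixed $\mu>0$,
\begin{equation}\label{eq:BLY}
[\mathsf k-\mu\rho]+\kappa\mu^{5/2}p\ \ge\ \frac{c_\mu}R\min(p,1-p)-\frac{\epsilon_R}R\big(p+[\rho]\big).
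\end{equation}
\end{proposition}

By scaling we may take $\mu=1$. For $k,k'\in\RR^3$, with primes denoting functions of $k'$, put $\xi=k^2-1$, $\xi_-=\max(-\xi,0)$, $\chi=1(k^2\le\frac94)$ and $\bar\chi=1-\chi$. Define
\begin{gather*}
A=|\xi|-\lambda k^2\bar\chi\ge0,\qquad Z=\xi_-+\xi_-'+Z_1,\qquad\phi=\frac Z{A+A'},\\
Z_1=\frac\lambda4\Big(k^2\chi+k'^2\chi'-2k\cdot k'(1-\bar\chi\bar\chi')+\frac94(\chi-\chi')^2\Big).
\end{gather*}
Let $\sm(q)\in L^2(\RR^3)$ be the function $k\mapsto A(k)^{1/2}\phi(k,k-q)$. Then $\|\sm(0)\|^2=8\pi/15$, and we put $\sJ(q)=8\pi/15-\|\sm(q)\|^2$.

\begin{lemma}[The multiplier]\label{lem:mult}
We have $\sJ(q)\ge c\min(q^2,1)$. There is a bounded function $\varpi$ with $\varpi(s)\to0$ as $s\to0$ such that
\[
\|\sm(q)-\sm(q')\|^2+|\sJ(q)-\sJ(q')|\le\varpi(|q-q'|)\big(\min(q^2,1)+|q-q'|\big).
\]
\end{lemma}

Lemma~\ref{lem:mult} is proved in Appendix~\ref{app}.

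\begin{proof}[Proof of Proposition~\ref{prop:BLY}]
Let $\vartheta=\vartheta_1((\cdot-y)/R)$. Let $0\le\tilde\vartheta\le1$ be a smooth cutoff on the same scale that equals one on $\operatorname{supp}\vartheta$. Put $U=2P-1_\Omega$, $\tilde U=\tilde\vartheta U$ and $D=-i\nabla$.

The time reverse $\gamma^-$ of $\gamma$ acts in the range of $1_\Omega-P$. So $G=\gamma+\gamma^-$ satisfies $0\le G\le1$ and commutes with $U$. Put $G_\vartheta=\vartheta G\vartheta$ and $F=UG_\vartheta=\vartheta(\gamma-\gamma^-)\vartheta$. For a real kernel $f$ define, in momentum space,
\[
\cL(f)=\re\iint f(k,k')\,\tr_{\mathbb C^2}F(k',k)\tilde U(k,k')\,dk\,dk' .
\]
Then $\cL$ is unchanged when $k$ and $k'$ are exchanged in $f$. For a function $f$ of one momentum,
\begin{equation}\label{eq:L}
\cL(f)=\tr f(D)G_\vartheta,\qquad|\cL(ff')|\le\tr f(D)^2G_\vartheta .
\end{equation}

Let $\mathcal Q$ be twice the integral of $\mathsf k-\rho$ for the function $\vartheta\psi$. Since $\nabla\psi=0$ almost everywhere outside $\Omega$, we may replace $P$ by $(1+\tilde U)/2$ in it. Therefore
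\[
\mathcal Q=\tr\big((1-\tfrac\lambda2)D^2-1\big)G_\vartheta+\tfrac\lambda2\cL(k\cdot k').
\]
By \eqref{eq:L}, $\cL(k\cdot k'\bar\chi\bar\chi')\ge-\tr D^2\bar\chi\,G_\vartheta$ and $\cL((\chi-\chi')^2)\ge0$. Hence
\[
\mathcal Q\ge\tr AG_\vartheta-\cL(Z)=\tr AG_\vartheta-2\cL(A\phi).
\]
Let $\mathsf Y$ be the operator with kernel $\phi(k,k')\tilde U(k,k')$. We apply Cauchy--Schwarz to the Hilbert--Schmidt operators $G^{1/2}U\vartheta A^{1/2}$ and $A^{1/2}\mathsf Y\vartheta G^{1/2}$. Using $G\le1$, we obtain
\begin{equation}\label{eq:Q}
\mathcal Q\ge-\|A^{1/2}\mathsf Y\vartheta\|_{\rm HS}^2=-(2\pi)^{-3}\int\vartheta^2\,\|\sm(D)\tilde U\|^2 .
\end{equation}
The last norm includes the Hilbert--Schmidt norm on $\mathbb C^2$.

Put $\cO(V)=\int\min(q^2,1)|\hat V(q)|^2dq$. In Fourier space, the integral in \eqref{eq:Q} contains the factor $\widehat{\vartheta^2}(q-q')$, multiplied by
\[
\langle\sm(q),\sm(q')\rangle=\tfrac{8\pi}{15}-\tfrac12\sJ(q)-\tfrac12\sJ(q')-\tfrac12\|\sm(q)-\sm(q')\|^2 .
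\]
Both $\hat\vartheta$ and $\widehat{\vartheta^2}$ decay rapidly beyond the scale $1/R$. Lemma~\ref{lem:mult} and Cauchy--Schwarz therefore let us drop the last term and commute one factor $\vartheta$ through $\sJ(D)$. The error is at most $\epsilon_R(\cO(\vartheta U)+\cO(\tilde U)+R^{-1}\|\tilde U\|_2^2)$. Since $|U|^2=2\cdot1_\Omega$, we find
\[
\mathcal Q+2\kappa\int\vartheta^21_\Omega\ge c\,\cO(\vartheta U)-\epsilon_R\big(\cO(\tilde U)+R^{-1}\|\tilde U\|_2^2\big).
\]

Now $\mathcal Q/2=\int\vartheta^2(\mathsf k-\rho)-\int\rho\,\vartheta\Delta\vartheta$. Also, $\cO(V)$ is comparable to $\int dx\int_{|v|\le1}|V(x+v)-V(x)|^2dv$. Put $\operatorname{osc}(x)=\int_{|v|\le1}|U(x+v)-U(x)|^2dv$, and integrate over $y$ with the weight $e^{-|y|/R}$. The error $\epsilon_R\cO(\tilde U)$ is absorbed by neighbouring values of $y$, and we get
\[
[\mathsf k-\rho]+\kappa p\ge c\,[\operatorname{osc}]-\epsilon_RR^{-1}(p+[\rho]).
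\]
Let $f$ be $1_\Omega$ mollified on the unit scale. Then $[|\nabla f|+|f-1_\Omega|]\le C[\operatorname{osc}]$. The log-concave measure $e^{-|x|}dx$ satisfies the Cheeger inequality \cite{Bob}, so $\inf_s[|f-s|]\le CR[|\nabla f|]$. Thus $[\operatorname{osc}]\ge cR^{-1}\min(p,1-p)$.
\end{proof}

\section{Local Energy Bounds}\label{sec:local}

\begin{proposition}[Local bounds]\label{prop:local}
Let $\mu=1+o(1)$. There is $\epsilon_R\to0$ such that, with $\fe'=\hat\fe+\epsilon_R/R$, the following form inequalities hold at every point, for $R$ large and $J$ small.
\begin{enumerate}
\item[(a)] $0\le\hat r\le C\fe'$ and $\hat t+\hat\nu\le C(1+\fe')$.
\item[(b)] On the subspace $\hat\nu\ge\rho_0/8$, we have $\hat a\le CR\,\fe'$.
\item[(c)] On the subspace $\hat\nu\le7\rho_0/8$, we have $\hat\fe\ge cR^{-1}\hat\nu-o(1)$.
\item[(d)] For each $\iota>0$ and $R\ge R(\iota)$, we have $\dist(\hat\nu,\{0,\rho_0\})\le\iota+C_\iota R\,\fe'$.
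\end{enumerate}
Moreover, translation-invariant states with bounded $t$ satisfy, for each fixed $\mu'>0$,
\begin{equation}\label{eq:TF}
t-\mu'\nu+\mu'^{5/2}(\kappa-a)\ge-o(1).
\end{equation}
\end{proposition}

Applying \eqref{eq:P2} on cubes of side $\theta\ell$ gives
\begin{equation}\label{eq:tight}
\int w\nu\le C\theta^{-3}\int w+C\theta^2\int wt
\end{equation}
for weights $w$ that vary by a bounded factor on these cubes. In particular $\hat\fe\ge\hat t/2-C$. We also have $\hat r\le C(\hat t+\hat\nu)$. So a sequence of vectors violating one of the claims would have bounded $\langle\hat t\rangle$, and the next lemma applies to it.

\begin{lemma}[Classical limit]\label{lem:limit}
Fix $R$. Let $\Psi$ be normalized vectors with $\langle\hat t_0\rangle$ bounded as $J\to0$. Along a subsequence there are random $(\Omega,P,\psi)$ as in Section~\ref{sec:texture} such that
\[
\liminf\langle\hat t_0-c\hat r_0\rangle\ge\EE[\mathsf k],\qquad\lim\langle\hat\nu_0\rangle=\EE[\rho],\qquad\limsup\langle\hat a_0\rangle\le\kappa\,\EE(1-p).
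\]
If the vectors lie in the spectral subspace of $\hat\nu_0$ for a closed interval $I$, then $[\rho]\in I$ almost surely.
\end{lemma}

\begin{proof}
For test functions $\varphi$, consider the bounded operators $\int\varphi\,\sG_{B_x}\bar E_{B_x}$ and $\int\varphi\,a$. They commute with all $n_x$. Their commutators with each other, and with $h[u]=\ell^{-3/2}\sum u(x/\ell)h_x$, are $O((b/\ell)^{3/2})$.

By a diagonal argument, the expectations of all polynomials $F$ in these operators converge. The limit is the law of random fields $P(x)\ge0$ and $a(x)\ge0$ with $\tr P\le1$. Since $\|h[u]\|\le\|u\|_2$, the Radon--Nikodym theorem gives a random operator $0\le\gamma\le1$ that represents the limits of $\langle Fh[u]^*h[u']\rangle$. We write it in terms of $\psi$ as before.

\smallskip\noindent\underline{Density.} Put $\psi_b(x)=\ell^{3/2}h(g_x)\Psi$. By \eqref{eq:hh} and Lemma~\ref{lem:P}, $\psi_b$ is within $O(\theta)+o(1)$, in $L^2_{\rm loc}$, of the analogous average on the scale $\theta\ell$. Limits of expressions quadratic in $\psi_b$ may therefore be computed with $\psi$.

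Again by \eqref{eq:hh}, $h(g_x)^*h(g_x)$ differs from $n(g_x)$ by $n(g_x^2)$ and by a nonnegative operator. The latter is at most $Cn(g_x)$ and has expectation $O(b^{-1}\langle T_{B_x}\rangle)$. Hence $\langle F^*F\hat\nu_0\rangle\to\EE|F|^2[\rho]$, where \eqref{eq:tight} controls the tails of $\varrho_R$. This gives both claims about $\hat\nu_0$.

\smallskip\noindent\underline{Alignment.} By \eqref{eq:align}, $\langle\psi_b,(1-\bar E_{B_x})\psi_b\rangle\to0$ in $L^1_{\rm loc}$. The vector $(1-\sG_{B_x})\psi_b(x)$ comes from the sectors with $N_{B_x}\ge2$ or $M_{B_x}\ge M_0-1$. It tends to zero in $L^2_{\rm loc}$ by \eqref{eq:P2} and \eqref{eq:b}. Thus $P\psi=\psi$. Since $\tr P\le1$, the matrix $P$ is a rank-one projection on $\Omega:=\{\rho>0\}$.

In the range of $\sG_B$, the bonds of $B$ carry at most $6M_0$ singlets. So $a\le C(1-\tr P)$, which vanishes on $\Omega$. Also $a\le\kappa$, by \eqref{eq:AF} applied to $F\Psi$. This gives the bound on $\hat a_0$.

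\smallskip\noindent\underline{Energy.} By \eqref{eq:crude}, the rescaled difference quotient $X_j$ of $\psi_b$ is bounded in $L^2(\varrho_R)$. Test it against finite sums $\Theta(x)=\sum_i\varphi_i(x)F_ih[u_i]\Psi$, with spinor-valued $\varphi_i$. The pairing converges to that of $\partial_j\psi$, so $\psi\in H^1_{\rm loc}$.

We have $(1-\lambda+\lambda s)^{-1}\le(1-\lambda s)/(1-\lambda)$ for $s\in[0,1]$. Hence, pointwise in $x$,
\[
\langle X_j,\sG(1-\lambda+\lambda\bar E)X_j\rangle\ge2\re\langle X_j,\Theta\rangle-2\|X_j\|\,\|(1-\sG)\Theta\|-\frac{\langle\Theta,(1-\lambda\sG\bar E+o(1))\Theta\rangle}{1-\lambda}.
\]
Integrate against $\varrho_R$ and pass to the limit, in which $\sG$ becomes $\tr P$ and $\sG\bar E$ becomes $P$. Now let the limit of $\Theta$ approach $(1-\lambda+\lambda P)\partial_j\psi$. This function vanishes outside $\Omega$, so the middle term disappears. We obtain $\liminf\int\varrho_R\ell^5\langle\cK_{B_x}\rangle\ge\EE[\mathsf k]$. Finally use \eqref{eq:I} and \eqref{eq:b}, and let $\|g\|_2\to1$ and $\epsilon\to0$. We then reset $P=0$ outside $\Omega$.
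\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
By Lemma~\ref{lem:limit}, it suffices to bound $\mathsf e=[\mathsf k-\rho]+\kappa p$ from below. We use \eqref{eq:BLY} at $\mu=1$ and $\mu=1\pm\theta$, and recall that $\frac52\kappa=\rho_0$. For each fixed $\theta\in(0,\frac12]$ this gives
\[
\mathsf e\ge\max\Big\{\frac cR\min(p,1-p),\ \theta\big|[\rho]-\rho_0p\big|-C\theta^2p\Big\}-\frac{\epsilon_R}R\big(p+[\rho]\big).
\]
In particular $\mathsf e\ge-\epsilon_R/R$ and $\mathsf e\ge c[\rho]-C$, which gives (a).

For (b), use the first entry if $p\ge\frac1{16}$, and otherwise the second with a small $\theta$. For (c), use the first entry if $p\le\frac{15}{16}$ and $[\rho]\le2\rho_0p$, and otherwise the second.

In the same way, $\mathsf e\ge c_\iota/R$ if $\iota/2\le[\rho]\le\rho_0-\iota/2$, and $\mathsf e\ge c_\iota[\rho]$ if $[\rho]\ge\rho_0+\iota/2$. A smooth partition of unity in $\hat\nu$ has IMS error $O(C_\iota R^{-5})$, so (d) follows. Finally, \eqref{eq:TF} follows from Lemma~\ref{lem:limit} and \eqref{eq:BLY} by letting $R\to\infty$.
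\end{proof}

\section{Gluing of States}\label{sec:glue}

We partition the torus into \emph{boxes} of lattice side $\lfloor b/20\rfloor$. We group the boxes into cubic \emph{cells} of rescaled side $R'=R/100+o(1)$.

A state $\omega$ is called \emph{slow} if it commutes with $N$ and if translating a nonnegative operator by $y$ changes its expectation by at most a factor $e^{|y|/R}$. We write $t(x),\nu(x),\dots$ for the expectations of the densities. Let $\zeta(s)=1$ for $s\le\frac23$, and $\zeta(s)=\cos(\frac\pi2(3s-2))$ for $\frac23\le s\le1$.

\begin{proposition}[Gluing]\label{prop:glue}
For $i=1,2$, let $\omega_i$ be a slow state and $\Lambda_i$ a union of cells. Let $s_i$ be a function with values in $[0,1]$ and Lipschitz constant at most $2$ that vanishes on $\Lambda_i$. Suppose that the sets $\{s_i<1\}$ are at distance at least $1$ from each other, and that $\mu=1+o(1)$. Given $\eta>0$, for $R\ge R(\eta)$ and small $J$ there is a state $\omega'$ with
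\begin{align*}
\omega'(\cE_\mu)\le{}&\sum_i\int\zeta(s_i)^2\fe_i+o(1)\,|(\Lambda_1\cup\Lambda_2)^c|\\
&+\sum_i\int_{\{s_i<1\}\setminus\Lambda_i}\Big(C|\nabla s_i|^2(\nu_i+1)+a_i+\eta(t_i+\nu_i)+C_\eta r_i\Big).
\end{align*}
\end{proposition}

The new state agrees with $\omega_i$ on $\Lambda_i$. Elsewhere it consists of spinless fermions in a classical texture. The point of the bound is that a collar of width $W$ costs only $O(1/W)$ per unit area when $a_i$ and $r_i$ are small.

\begin{proof}
In the first three steps we treat one state, drop the index $i$, and purify $\omega$ to a vector $\Psi$. Fix a profile $g$ with $\|g\|_2^2\le1+\eta$, and put $\delta_x^2=b^2\ell^{-5}(t+\nu)(x)$. Slowness, Lemma~\ref{lem:P} and \eqref{eq:b} give
\begin{equation}\label{eq:delta}
\omega(T_{yy'})+b^{-3}\omega(n_yM_{B_x})\le C\delta_x^2\qquad(y,y'\in B_x).
\end{equation}
Constants multiplying $\delta_x$ may depend on $\eta$.

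\smallskip\noindent\underline{Step 1: Measuring the spin direction.} We label a spin direction by a unit spinor $z$, chosen so that $\langle E_x\rangle=|z\rangle\langle z|$ for a spin in that direction. The operator $h_{x,z}=\sum_\sigma\bar z_\sigma h_{x\sigma}$ fills a hole with such a spin, and $h_{x,z}^*h_{x,z}=n_x$.

In a box $B$, let $\mathsf P_{S,z}$ project onto total spin $S$ with maximal component along $z$. Put $\sA_B(z)=\sum_S\sqrt{2S+1}\,\mathsf P_{S,z}$. Then $\int\sA_B(z)^2dz=1$ for the normalized measure on directions. The product $\sA$ over all boxes in $\Lambda^c$ is thus an isometry into functions of the outcomes $(z_B)$. All norms below include the integration over the outcomes. Put $P_B=|z_B\rangle\langle z_B|$.

The first moment of the measured unit vector is the operator $\mathbf S_B/(S_B+1)$. Consequently, for distinct boxes $B,B'\subset B_x$,
\begin{equation}\label{eq:moments}
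\pm(\sA^*P_B\sA-\bar E_B)\le Cb^{-3}(M_{B_x}+1),\qquad\sA^*|P_B-P_{B'}|^2\sA\le Cb^{-3}(M_{B_x}+1).
\end{equation}
For the second bound, express $\mathbf S_B\cdot\mathbf S_{B'}$ through the commuting spins $S_B$, $S_{B'}$ and $S_{B\cup B'}$.

For $x$ in a box $B\subset\Lambda^c$, define the spinors
\[
X(x)=\sA h(g_x)\Psi,\qquad F(x)=z_B\,h_{x,z_B}\sA\Psi .
\]
We claim that, for $y,y'\in B_x$,
\begin{equation}\label{eq:three}
\|P_B\sA(h_y-h_{y'})\Psi\|+\|(1-P_B)X(x)\|+\|F(x)-P_B\sA h_x\Psi\|\le C\delta_x .
\end{equation}
In the first two terms, use \eqref{eq:moments} to replace $\sA^*P_B\sA$ by an average of $E_w$. Then apply \eqref{eq:align}, the estimate preceding it, and \eqref{eq:delta}.

For the third term, $\|F(x)\|^2=\omega(n_x)$, and \eqref{eq:moments} gives $\|P_B\sA h_x\Psi\|^2\le\omega(n_x)+C\delta_x^2$. Since $h_{x,z}$ maps the range of $\mathsf P_{S,z}$ into that of $\mathsf P_{S+1/2,z}$, the cross term is
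\[
\sum_S\sqrt{(2S+1)(2S+2)}\int\omega(n_x\mathsf P_{S,z})\,dz\ge\omega(n_x).
\]
This proves \eqref{eq:three}. In particular, $\|F(x)-X(x)\|\le C\delta_x$.

Choose a partition of unity $\varphi_B$ on $\Lambda^c$, subordinate to the threefold enlarged boxes, with lattice gradient at most $C/b$. Put $\bar P=\sum_B\varphi_BP_B$. By \eqref{eq:moments} and the definition of $r$, with $\nabla$ the lattice gradient,
\begin{equation}\label{eq:gradP}
\big\||\nabla\bar P|X(x)\big\|^2\le C_\eta\ell^{-5}r(x),\qquad\big\||\bar P(x)-P_B|\sA h_y\Psi\big\|\le C\delta_x\quad(y\in B_x).
\end{equation}

\smallskip\noindent\underline{Step 2: Flattening the texture.} Choose a direction $z_0$ uniformly at random, the same for both states. Write a top eigenvector of $\bar P$ as $z=\cos\theta\,z_0+\sin\theta\,z_1$, with $z_1\perp z_0$ and $0\le\theta\le\pi/2$. Put $z(s)=\cos(\sigma\theta)z_0+\sin(\sigma\theta)z_1$. Here $\sigma=1$ for $s\le\frac13$, $\sigma=0$ for $s\ge\frac23$, and $\sigma$ is linear in between.

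Let $\chi_1(\bar P)$ be a Lipschitz cutoff that vanishes when the spectral gap of $\bar P$ is below $\frac14$ and equals one when it is above $\frac12$. Let $\chi_2(\theta)$ vanish near $\pi/2$ and equal one with probability $1-\eta$. Define
\[
\sM(\bar P,s)=\zeta(s)\,\chi_1\,\big(1-\min(3s,1)(1-\chi_2)\big)\,|z(s)\rangle\langle z| .
\]
This matrix is $C_\eta$-Lipschitz in $\bar P$ and $C$-Lipschitz in $s$. Put $v=\sM X$ and $\tilde F=\sM F$. Both are multiples of the new texture $\mathsf z(x):=z(s(x))$.

\smallskip\noindent\underline{Step 3: Energy of $v$.} The variation of $\bar P$ is controlled by \eqref{eq:gradP}. For fixed $\bar P$, the overlap $\langle z(s),z(s')\rangle$ is real and equals $1-O(|s-s'|^2)$. So the rotation contributes only at second order in $\nabla s$. On each bond $xx'$,
\[
\|\zeta'X'-\zeta X\|^2=\zeta\zeta'\|X'-X\|^2+(\zeta'-\zeta)\big(\zeta'\|X'\|^2-\zeta\|X\|^2\big).
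\]
By slowness, the last term is at most $C\ell^{-2}(|\nabla s|^2+R^{-2})\|X\|^2$, where $\nabla s$ is the rescaled gradient. On the event $\chi_2<1$ we use the triangle inequality instead. With \eqref{eq:II}, and after averaging over $z_0$, we obtain
\begin{equation}\label{eq:v}
\begin{aligned}
\ell^5\|\nabla v(x)\|^2&\le\zeta^2t+C|\nabla s|^2\nu+C\eta(t+\nu)+C_\eta r,\\
\ell^3\|v(x)\|^2&\ge\zeta^2\nu-C\eta(t+\nu).
\end{aligned}
\end{equation}
The second line uses \eqref{eq:hh}, \eqref{eq:three} and \eqref{eq:gradP}.

\smallskip\noindent\underline{Step 4: The new fermions.} Now put $\Lambda=\Lambda_1\cup\Lambda_2$, and let $\mathsf z=z_0$ outside the two collars. Take an independent spinless Fermi sea of momentum radius $\kF$, with annihilators $f^0_x$. Put $\zeta_0^2=1-\zeta(s_1)^2-\zeta(s_2)^2$. In the graded tensor product of the three systems, add the two versions of $v$ and the term $\zeta_0z_0f_x^0$ applied to the state. Do the same for $\tilde F$. We keep the names $v$ and $\tilde F$. The three summands are orthogonal, and the Fermi sea contributes $-\kappa\zeta_0^2+C|\nabla\zeta_0|^2+o(1)$ to $t-\mu\nu$.

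Let $\varepsilon=\ell^{-1/100}$ and $d_x=\varepsilon\min(\dist(x,\Lambda),\ell)$, in lattice units. Among functions on $\Lambda^c$ that are pointwise multiples of $\mathsf z$, let $u$ minimize $\sum(d_x^2|\nabla u|^2+|u-\tilde F|^2)$. The map $\tilde F\mapsto u$ is a linear contraction that depends only on the classical data. Test the Euler--Lagrange equation with $(u-v)/d^2$. Since $|\nabla d|\le C\varepsilon$, we get
\begin{equation}\label{eq:filter}
\|(u-v)/d\|^2+(1-C\varepsilon^2)\|\nabla u\|^2\le\|\nabla v\|^2+2\|(\tilde F-v)/d\|^2 .
\end{equation}
We have $\|\tilde F(x)-v(x)\|\le C\delta_x$ on the collars, and $\tilde F=v$ elsewhere. So $\ell^2$ times the last term in \eqref{eq:filter} is at most $Cb^2\varepsilon^{-2}\ell^{-1}=o(1)$ times the integral of $t_i+\nu_i$ over the collars. Moreover, $\|u-v\|\le\varepsilon\ell\|(u-v)/d\|$. Thus $u$ obeys the integrated form of \eqref{eq:v}, up to negligible errors.

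It remains to realize $u$ by a state. After adding a fourth, unoccupied state to each old site, $h_{x,z_B}$ extends to a canonical fermion annihilator. So $u(x)$ is $\mathsf z(x)$ times a linear combination $f_x$ of canonical annihilators, applied to the measured state. The coefficient matrix is a contraction, because $\|\sM\|\le\zeta$. By adding empty modes we may therefore assume that the $f_x$ satisfy the canonical anticommutation relations. They anticommute with the fermion operators of $\omega_i$ on $\Lambda_i$.

Restrict the state to these operators and the $f_x$. At $x\in\Lambda^c$, read an occupied mode as a hole and an empty mode as an electron with spin $\mathsf z(x)$. Averaging over the classical data defines $\omega'$.

On $\Lambda$ the energy is unchanged. On $\Lambda^c$, the kinetic energy of a bond is $\|u(x)-u(x')\|^2$, the hole density is $\|u(x)\|^2$, and we drop the nonpositive exchange term. If $x'\in\Lambda$ is adjacent to $x\notin\Lambda$, then
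\[
\omega'(T_{xx'})=\big\||\mathsf z(x)\rangle\langle\mathsf z(x)|\,\sA h_{x'}\Psi-u(x)\big\|^2\le C\delta_x^2+2\|u(x)-v(x)\|^2
\]
by \eqref{eq:three} and \eqref{eq:gradP}. Here $d_x=\varepsilon$. By \eqref{eq:filter} and $b^2\ll\ell$, these bonds contribute a negligible error. Their exchange energy is $O(\ell^{-1})$ per unit area. Summing all contributions and renaming $\eta$ proves the claim.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Removing Interfaces}

We group the cells into \emph{blocks} of $K^3$ cells, with $K$ a multiple of $4$, and take $L$ to be an even multiple of the block side. Fix a smooth function $\varphi$ supported in $[-\frac1{10},\frac1{10}]$ with $\int\varphi^2=1$.

To \emph{measure} a cell with centre $y$ means to apply the Kraus operators $\varphi(\xi-\min(\hat\nu_y/\rho_0,1))$, $\xi\in\RR$. The cell is \emph{high} if $\xi>\frac12$ and \emph{low} otherwise. After the measurement, $\hat\nu\ge\rho_0/8$ on a high cell and its neighbours, and $\hat\nu\le7\rho_0/8$ on a low cell and its neighbours. By the IMS formula, the measurement raises the mean of $\cE_\mu$ by at most
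\begin{equation}\label{eq:meas}
CR^{-5}\langle\min(\hat\nu_y,\rho_0)\rangle .
\end{equation}
These operators are functions of the hole configuration. So the outcomes of all cells have a joint law that does not depend on which cells are actually measured.

A block is \emph{full} if at most a fraction $\eta_0$ of its cells is low. Blocks are adjacent if they touch. Given a set $\mathcal S$ of seed blocks, let $\cC$ be the union of those connected components of non-full blocks that meet $\mathcal S$. Let $\partial\cC$ be the set of blocks adjacent to $\cC$ and not in it. These blocks are full. We write $|\cC|$ for the rescaled volume and $\#$ for cardinality.

\begin{proposition}[Peierls estimate]\label{prop:peierls}
There are constants $\eta_0,K,a_0>0$ such that the following holds for $R$ large, $J$ small and $\mu=1+o(1)$. Let $\omega_1,\omega_2$ be states that commute with $N$. Suppose that $\omega_2$ is translation invariant, with $\fe_2\le0$ and $a_2\le a_0$. Then, with $\cC$ defined by the outcomes in $\omega_1$,
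\[
\min\cE_\mu\le\omega_1(\cE_\mu)+C_KR^{-5}\,\#\mathcal S+\EE\big[\fe_2|\cC|-\#\partial\cC\big].
\]
\end{proposition}

\begin{proof}
Measure the seeds. Whenever a block is found to be non-full, measure its neighbours. This explores exactly $\mathcal S\cup\cC\cup\partial\cC$. Fix the outcomes, and average the conditioned state over translations with the weight $\varrho_R$. The result $\bar\omega_1$ is slow and has the same total energy. Its densities are the conditional expectations of $\hat t,\hat\nu,\dots$, so Proposition~\ref{prop:local} applies to them.

Let $\cZ_j$ consist of the cells within $\ell^\infty$-distance $j$ of $\cC$, counted in cells. Call $\cZ_j\setminus\cZ_{j-1}$ the $j$-th layer. For $1\le j\le K/2$ it has at most $CK^2\#\partial\cC$ cells. Choose $j$ uniformly in $(K/4+3,K/2]$. We apply Proposition~\ref{prop:glue} to $\bar\omega_1$ and $\omega_2$, with $\Lambda_1=\cZ_j^c$, $\Lambda_2=\cZ_{j-3}$ and
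\begin{gather*}
s_1=\min\big(1,\varsigma\dist(\cdot,\Lambda_1)\big),\qquad s_2=\min\big(1,\dist(\cdot,\Lambda_2)/W\big),\\
\varsigma=\max\big(1/W,\ 1-\dist(\cdot,\text{measured low cells})/R'\big).
\end{gather*}
Thus the collar is wide except near low cells. The state $\omega_2$ contributes at most $\fe_2|\cC|$, and we gain $\int(1-\zeta(s_1)^2)\fe_1$. Let $\bar a$ denote the mean of $a_1$ over a cell.

\smallskip\noindent\underline{Gain on low cells.} Let $\tau=R^{-8}$. Choose smooth functions of $\hat\nu_y/\tau$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ below $\frac12$ and $\chi_1=0$ above $1$. The IMS error in $\hat\fe_y$ is at most $CR^{-2}\hat\nu_y$. On the support of $\chi_2$, the term $o(1)$ in Proposition~\ref{prop:local}(c) can be absorbed. So on low cells,
\begin{equation}\label{eq:low}
\hat\fe_y\ge cR^{-1}\hat\nu_y-C\hat\nu_y1(\hat\nu_y\le\tau)+\chi_1^2(\kappa_L-\hat a_y).
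\end{equation}
We integrate this over the low cells of $\cZ_{j-1}$. Note that $\chi_1=0$ on high cells. The last two terms can be estimated for each hole configuration separately.

If $\hat\nu_y\le\tau$, every hole is farther than $4R\log R$ from $y$. For a given hole, move $y$ towards it by $2R\log R$. The contribution of that hole grows by a factor at least $cR^2$, and volumes shrink by at most a factor $4$. The new point has $\hat\nu\le R^2\tau$, so it lies in a low cell unless it has left $\cZ_{j-1}$. Writing $\mathcal N$ for the integral of $\hat\nu$ over the low cells of $\cZ_{j-1}$, we get
\[
\int_{\cZ_{j-1}}\hat\nu\,1(\hat\nu\le\tau)\le CR^{-2}\mathcal N+C_KR^{-4}\#\partial\cC .
\]
By \eqref{eq:AF}, the last term of \eqref{eq:low} integrates to at least $-o(1)(\mathcal N+\#\partial\cC)$. So the low cells give a gain of at least $c\mathcal N/R-C_KR^{-4}\#\partial\cC$.

Let $\mathcal I$ be the set of low cells in $\cZ_{K/4}$ that share a face with a high cell. Then $\mathcal N\ge cR^3\#\mathcal I$. For each block of $\partial\cC$, choose an adjacent block of $\cC$ and enlarge it by $K/4$ cells. The enlarged cube has at least $\eta_0K^3$ low cells and at least $(\frac1{64}-\eta_0)K^3$ high cells. The isoperimetric inequality in a cube gives
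\begin{equation}\label{eq:iso}
\#\mathcal I\ge c\,\eta_0^{2/3}K^2\,\#\partial\cC .
\end{equation}

\smallskip\noindent\underline{Gain on high cells.} By Proposition~\ref{prop:local}(b), each high cell of $\cZ_{j-1}$ gives a gain of at least $cR^2\bar a-\epsilon_RR^2$. A block of $\cC$ that contains a high cell also contains a cell of $\mathcal I$. By \eqref{eq:iso}, there are at most $C_K\#\mathcal I$ high cells in $\cC\cup\partial\cC$. So the terms $\epsilon_RR^2$ are negligible.

The same count bounds the measurement cost. We apply \eqref{eq:meas} at each step of the exploration, noting that later measurements do not change the mean of a function of the hole configuration. The total cost is at most the mean of $CR^{-8}\mathcal N+C_KR^{-5}(\#\mathcal I+\#\mathcal S)$.

\smallskip\noindent\underline{Gluing cost.} Consider a cell of the $j$-th layer. We use Proposition~\ref{prop:local}(a) and the slow variation of $t_1,\nu_1,r_1$. Let $\bar\fe'\ge0$ be the mean of $\fe'$ over the central half of the cell, where $\zeta(s_1)=0$. The collar integral over this cell is at most
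\[
CR^2\Big(\frac1W+W\eta+1(\text{the cell touches a low cell})+W\bar a\,1(\text{the cell is high})\Big)+C_\eta WR^2\,\bar\fe' .
\]
The gain from this same cell is at least $cR^3\bar\fe'-\epsilon_RR^2$. For large $R$ it absorbs the last term. The collar of $\omega_2$ costs at most $CR^2(W^{-1}+W\eta+Wa_0)+C_\eta W\epsilon_RR$ per cell.

Now average over $j$. The blocks of $\partial\cC$ are full, so the mean number of cells of the $j$-th layer that touch a low cell is at most $C\eta_0K^2\#\partial\cC$. A high cell in layer $i$ costs $CR^2W\bar a$ with probability at most $C/K$. It gains $cR^2\bar a$ with probability $\mathbb P(j>i)$. The gain dominates except in the outermost $CW$ layers, where we use $\bar a\le C$. The remaining cost is at most
\[
CR^2K^2\Big(\eta_0+\frac1W+W\eta+Wa_0+\frac{W^2}K+C_{\eta,W}\,\epsilon_R\Big)\#\partial\cC .
\]
Compare this with the gain $cR^2\eta_0^{2/3}K^2\#\partial\cC$ from \eqref{eq:iso}. We choose $\eta_0$ small, then $W$ large, then $\eta$ and $a_0$ small, then $K$ large, and finally $R$ large. This proves the claim.
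\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\underline{Leading order.} Fix a small $\theta>0$ with $2\kappa\theta\le a_0$. The ground state hole number of $\cE_\mu$ is monotone in $\mu$, and we may take mixtures at its jumps. So for each $L$ there are a value $\mu=\mu_L$ and a translation-invariant minimizer $\omega$ of $\cE_\mu$, commuting with $N$, with $\nu=(1-\theta)\rho_0$.

We have $-\mu\nu\le\fe\le0$. Comparison with a polarized Fermi sea of density $8\rho_0$ shows that $\mu$ and $t$ are bounded. Take a subsequential limit as $J\to0$, and put $\bar p=1-a/\kappa\in[0,1]$. By \eqref{eq:TF} and the two trial states of the introduction, for all $\mu'>0$,
\begin{equation}\label{eq:sandwich}
(\mu'-\mu)\nu+\kappa\bar p\,(1-\mu'^{5/2})\le\fe\le\min\{0,\ \kappa(1-\mu^{5/2})\}.
\end{equation}
If $\mu<1$, the choice $\mu'=1$ is a contradiction. If $\mu>1$, the choice $\mu'=\mu$ forces $\bar p=1$ and maximizes the left side. Then $\nu=\rho_0\mu^{3/2}>\rho_0$, which is again a contradiction. So $\mu=1$. The left side is now maximal at $\mu'=1$, which gives
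\begin{equation}\label{eq:lever}
\nu=\rho_0(1-a/\kappa).
\end{equation}
In particular, $a\le a_0$ in $\omega$ for small $J$.

Consider any translation-invariant state with $\fe\le o(1)$. By Proposition~\ref{prop:local}(d), the mean of $\dist(\hat\nu,\{0,\rho_0\})$ is as small as we wish, once $R$ is large. The values of $\hat\nu$ at neighbouring cells differ by at most a factor $1.1$. So we have the following dichotomy, outside an event of arbitrarily small probability.

\smallskip\noindent$(*)$\quad A given block either has $\hat\nu$ close to $\rho_0$ throughout and is full, or has $\hat\nu$ close to $0$ throughout and is not full.

\smallskip\noindent\underline{Proof of (i).} Apply Proposition~\ref{prop:peierls} with $\omega_1=\omega_2=\omega$ and one seed. Since $\omega$ is a minimizer,
\[
\EE\big[|\fe|\,|\cC|+\#\partial\cC\big]\le C_KR^{-5}.
\]
By $(*)$ and $\nu=(1-\theta)\rho_0$, the seed is non-full with probability at least $\theta/2$. For large $R$, the probability that $\partial\cC\ne\emptyset$ is below $\theta/4$. Hence $\cC$ is the whole torus with probability at least $\theta/4$. We conclude that
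\[
0\ge\min\cE_{\mu_L}=\fe\,(L/\ell)^3\ge-C_K/\theta
\]
for \emph{fixed} small $J$, uniformly in large $L$.

Let $L\to\infty$ along a subsequence with $\mu_L\to\mu$. Then $e(\delta)\ge e(0)+(\mu\ell^{-2}-6)\delta$ for all $\delta$. Equality holds at $\delta=(1-\theta)\rho_0\ell^{-3}$, by the definition of $\omega$ and convexity. So $e$ is affine up to this density, with slope $-6+(1+o(1))\ell^{-2}$. In particular, the whole sequence $\mu_L$ converges.

For $\delta\le\delta_c$, the translation average $\omega_1$ of a ground state with $N/L^3\to\delta$ satisfies $\omega_1(\cE_{\mu_L})-\min\cE_{\mu_L}=o(L^3)$ as $L\to\infty$. Therefore \eqref{eq:sandwich} and \eqref{eq:lever} hold for it in the limit $J\to0$. Taking $\delta=\delta_c$ gives $\delta_c\le(1+o(1))\rho_0\ell^{-3}$. Since $\theta$ was arbitrary, (i) follows. Equation \eqref{eq:lever} is also the second claim of (ii).

\smallskip\noindent\underline{Proof of (ii).} Apply Proposition~\ref{prop:peierls} to this $\omega_1$ and to $\omega_2=\omega$. Let each block be a seed independently with probability $\mathsf p$. As $L\to\infty$, the mean number of blocks in $\partial\cC$, per block of the torus, is at most $C_KR^{-5}\mathsf p$.

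A non-full component with $v\le1/\mathsf p$ blocks is explored with probability at least $\mathsf pv/2$, and it has nonempty boundary. Each block is adjacent to at most $26$ components. So these small components occupy a mean volume fraction of at most $C_KR^{-5}$, whatever the value of $\mathsf p$.

A larger component is explored with probability at least $\frac12$. So the boundary of the union $\mathcal V$ of the large components has density $O(\mathsf p)$. Fix $m$ and let $\mathsf p\to0$. With probability tending to one, a cube of side $m$ lies inside $\mathcal V$ or outside it.

By $(*)$, Proposition~\ref{prop:local}(d) and the bound on small components, the spatial mean of $\EE|\hat\nu-\rho_01_{\mathcal V^c}|$ is below $\epsilon\rho_0/2$ for large $R$. As $m\to\infty$, the integral of $\hat\nu$ over the cube differs from its hole number by $o(m^3)$ in mean. Together with (i), this proves the first claim of (ii).
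\end{proof}

\appendix

\section{Estimates on the Multiplier}\label{app}

We prove Lemma~\ref{lem:mult}. We write $q$ for $|q|$ and put $I=\frac{15}{8\pi}\|\sm(q)\|^2$. We use the variables
\begin{gather*}
s=k^2,\qquad s'=k'^2,\qquad u=1-s,\qquad u'=1-s',\qquad y=s'-\tfrac94,\\
\beta=\lambda/4=0.0875,\qquad d=\beta q^2,\qquad z=q^2/4 .
\end{gather*}
By symmetry, $\|\sm(q)\|^2=\frac12\int Z^2/(A+A')\,dk$. In bipolar coordinates $dk=\frac\pi{2q}\,ds\,ds'$. Hence
\[
I=\frac{15}{16q}\iint\frac{Z^2}{A+A'}\,ds\,ds',\qquad s\le s',\quad|q-\sqrt s|\le\sqrt{s'}\le q+\sqrt s .
\]
The integrand vanishes for $s>\frac94$. Otherwise it equals
\[
\frac{(u_++u_+'+d)^2}{|u|+|u'|}\quad(y\le0),\qquad\frac{(u_++d-\beta y)^2}{|u|+0.4625+0.65y}\quad(y>0).
\]

\subsection{The Range $q\le5/2$}

We bound $I$ by a sum of five terms.

\smallskip\noindent\underline{The term $I_1$.} We integrate $u+u'+2d$ over $s'\le1$, and $(u+d)^2/(s'-s)$ over all $s\le1<s'$. Both integrands equal
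\[
\int_0^1\big(2v_++2d\,1(v>0)+d^2\delta(v)\big)\,d\sigma,\qquad v=\sigma u+(1-\sigma)u' .
\]
Integrating first over $k$, we find for $q\le2$
\[
I_1=\int_0^1\Big(w^{5/2}+\frac52d\,w^{3/2}+\frac{15}8d^2w^{1/2}\Big)dx,\qquad w=1-z(1-x^2).
\]
Using $w^{n+1/2}\le(w^n+w^{n+1})/2$, we obtain
\[
I_1\le1-0.791z+0.422z^2-0.071z^3 .
\]
This bound is at most $1-0.144q^2$ for $q\le1.5$, and it is convex in $q$ on $[1.5,2]$. For $q\ge2$,
\[
I_1=\frac{15}{2q^2}\int_0^1k^2(1-k^2+d)^2\,\frac{\operatorname{artanh}(2k/q)}{2k/q}\,dk .
\]
This is convex in $q$, as one sees from the power series. At $q=2.5$, the bound $\operatorname{artanh}x\le x+0.584x^3$ for $x\le0.8$ gives $I_1\le0.453$.

\smallskip\noindent\underline{The term $I_2$.} We integrate $d^2/|u+u'|$ over $s'\le1$ and over $1<s\le s'\le\frac94$. Since $s+s'\ge2z$,
\[
I_2\le\tfrac{15}{16}\beta^2q^3\big(\tfrac54\log2+1-z\big)\le\min(0.0142q^2,\ 0.051).
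\]

\smallskip\noindent\underline{The term $I_3$.} The region $s>1$, $0<y\le q^2$ gives
\[
I_3\le\frac{15\beta^2}{16q}\int_0^{q^2}(q^2-y)^2\log\Big(1+\frac{1.25}{0.4625+0.65y}\Big)dy .
\]
The logarithm is convex and decreasing, so it is at most $0.54+0.77(1-y/2)_+$. Thus $I_3\le0.00314q^5$, which is at most $0.0106q^2$ for $q\le1.5$. For $q\ge1.5$ we have the convex bound
\[
I_3\le0.00718\Big(0.18q^5+0.77\Big(q^3-\frac43q+\frac2{3q}\Big)\Big).
\]

\smallskip\noindent\underline{The term $I_4$.} This is the region $u_++d<\beta y$. There $|Z|\le\beta x$, where $0\le x=y-q^2\le X(s):=2q\sqrt s+s-\frac94$. We have $X\le3q$ and $X'\ge1+2q/3$. Bounding $x/(0.4625+0.65q^2+0.65x)$ by its value at $x=3q$ gives
\[
I_4\le\frac{0.097\,q^3}{(0.4625+1.95q+0.65q^2)(1+2q/3)}\le\min(0.0234q^2,\ 0.025q).
\]

\smallskip\noindent\underline{The term $I_5$.} It remains to bound the excess over the integrand of $I_1$ for $s\le1$ and $0<\beta y\le u+d$. Put $\sigma^2=(u+0.4625)/(u+1.25)\in[0.37,0.65]$. The excess is at most
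\[
\frac{(u+d)^2}{u+0.4625+0.65y}\Big(\Big(1-\frac{\beta y}{u+d}\Big)^2-\sigma^2\Big).
\]
The bracket is at most $(1-\sigma^2)(1-y/y_*)_+$, where $y_*=(u+d)(1-\sigma)/\beta$. We integrate in $y$ and use the tangent bound $(1+\zeta^{-1})\log(1+\zeta)-1\le0.2+0.226\zeta$. This gives
\[
I_5\le\frac{15}{16q}\int\frac{1.212\,(u+d)^2}{u+1.25}\,(0.2+0.226\zeta)\,du,\qquad\zeta=\frac{3.64\,(u+d)}{(u+1.25)(u+0.4625)} .
\]
For $q\le0.5$ the region is empty. For $0.5\le q\le1.5$ we have $\zeta\le1.55$ and $u+1.25\ge2\sqrt{1.05(u+d)}$. We also have
\[
u+d\le1-(1.5-q)^2+d\le1.02q-0.17\le0.85q^{6/5}.
\]
Hence $I_5\le0.082q^2$. For $1.5\le q\le2.5$ we use $\zeta\le4.31/(u+1.25)$ and integrate over $0\le u\le1$. The resulting bound is elementary and convex in $q$.

\smallskip
For $q\le1.5$ these estimates add up to $I\le1-0.013q^2$. On $[1.5,2]$ and on $[2,2.5]$, our bounds are convex in $q$. It therefore suffices to list their values at the endpoints:
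\[
\begin{array}{c|ccccc|c}
q&I_1&I_2&I_3&I_4&I_5&\text{sum}\\\hline
1.5&0.676&0.051&0.020&0.038&0.161&0.946\\
2&0.560&0.051&0.073&0.050&0.176&0.910\\
2.5&0.453&0.051&0.196&0.063&0.213&0.976
\end{array}
\]

\subsection{The Range $q\ge5/2$}

Write $s'=s+q^2+2q\sqrt s\,x$ with $|x|\le1$. For $y>0$ the integrand is $(X_0-X_1x)^2/(d_0(1+\varrho x))$, where
\[
X_0=u_++\beta(\tfrac94-s),\quad X_1=2\beta q\sqrt s,\quad d_0=|u|-1+0.65(s+q^2),\quad\varrho=\frac{1.3q\sqrt s}{d_0} .
\]
We have $d_0\ge0.594q^2$ and $\varrho\le0.882\min(\sqrt s,1)$. The case $y\le0$ occurs only for $s>1$, and there the same expression is an upper bound. Averaging over $x$ gives
\[
I\le\frac{15}2\int_0^{3/2}k^2\,\frac{X_0^2+\Phi\,(X_0\varrho+X_1)^2}{d_0}\,dk,\qquad\Phi=\int_0^1\frac{x^2\,dx}{1-\varrho^2x^2}\le0.74 .
\]
For $k\le1$, the fraction is at most $(X_0^2+0.74\,s\,(0.882X_0+0.4375)^2)/3.7125$. This polynomial contributes at most $0.463$. For $k\ge1$ we have $X_0\le0.11$ and $X_0\varrho+X_1\le3\beta q$, so this part contributes at most $0.530$. Hence $I\le0.993$, and the first claim of Lemma~\ref{lem:mult} follows.

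\subsection{Continuity}

In bipolar coordinates, $1/(A+A')$ is locally uniformly integrable. So $\sm$ is continuous away from $q=0$. For $q>3$, it consists of a function supported in $|k|\le\frac32$ and the translate by $q$ of another such function. Both depend uniformly continuously on $q$. Thus $\sm$ and $\sJ$ are bounded, and uniformly continuous away from the origin.

For small $q$, the formulas above give $I=1-\frac{19}{96}q^2+O(q^3)$. They also show that the part of $\sm$ coming from $Z_1$ has squared norm $O(q^3)$. The remaining part is $A^{1/2}(\xi_-+\xi_-')/(A+A')$. Its $q$-gradient is supported where $\xi\xi'<0$, and there its square is at most $C/(A+A')$. The integral of this bound is $O(1)$, so this part is Lipschitz in $L^2$.

Therefore, for small $q$ and $q'$, the left side of the second claim of Lemma~\ref{lem:mult} is at most $C(|q-q'|^2+|q||q-q'|+|q|^3)$. Together with uniform continuity away from the origin, this proves the claim.\qed

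\begin{thebibliography}{BLPS26}\footnotesize
\bibitem[BLPS26]{BLPS} N.~Benedikter, S.~Lill, M.~Porta, B.~Schlein, Upper bound on the correlation energy of a dense Fermi gas in the thermodynamic limit, arXiv preprint (2026).
\bibitem[Ber72]{Ber} F.~A.~Berezin, Covariant and contravariant symbols of operators, \emph{Math. USSR-Izv.} \textbf{6} (1972), 1117.
\bibitem[Bob99]{Bob} S.~G.~Bobkov, Isoperimetric and analytic inequalities for log-concave probability measures, \emph{Ann. Probab.} \textbf{27} (1999), 1903.
\bibitem[CEKO02]{CEKO} E.~W.~Carlson, V.~J.~Emery, S.~A.~Kivelson, D.~Orgad, Concepts in high temperature superconductivity, arXiv:cond-mat/0206217, Section 11.2.
\bibitem[CH56]{CH} K.~Compaan, Y.~Haven, Correlation factors for diffusion in solids, \emph{Trans. Faraday Soc.} \textbf{52} (1956), 786.
\bibitem[DS93]{DS} P.~Diaconis, L.~Saloff-Coste, Comparison theorems for reversible Markov chains, \emph{Ann. Appl. Probab.} \textbf{3} (1993), 696.
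\bibitem[DR90]{DR} B.~Dou\c{c}ot, R.~Rammal, \emph{Phys. Rev. B} \textbf{41} (1990), 9617.
\bibitem[DW89]{DW} B.~Dou\c{c}ot, X.~G.~Wen, Instability of the Nagaoka state with more than one hole, \emph{Phys. Rev. B} \textbf{40} (1989), 2719.
\bibitem[EBHA02]{EBHA} E.~Eisenberg, R.~Berkovits, D.~A.~Huse, B.~L.~Altshuler, Breakdown of the Nagaoka phase in the two-dimensional $t$--$J$ model, \emph{Phys. Rev. B} \textbf{65} (2002), 134437.
\bibitem[EKL90]{EKL} V.~J.~Emery, S.~A.~Kivelson, H.~Q.~Lin, Phase separation in the $t$--$J$ model, \emph{Phys. Rev. Lett.} \textbf{64} (1990), 475.
\bibitem[FLLS13]{FLLS} R.~L.~Frank, M.~Lewin, E.~H.~Lieb, R.~Seiringer, A positive density analogue of the Lieb--Thirring inequality, \emph{Duke Math. J.} \textbf{162} (2013), 435.
\bibitem[FLU02]{FLU} J.~K.~Freericks, E.~H.~Lieb, D.~Ueltschi, Segregation in the Falicov--Kimball model, \emph{Commun. Math. Phys.} \textbf{227} (2002), 243.
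\bibitem[FPS23]{FPS} L.~Fresta, M.~Porta, B.~Schlein, Effective dynamics of extended Fermi gases in the high-density regime, \emph{Commun. Math. Phys.} \textbf{401} (2023), 1701.
\bibitem[GB00]{GB} M.~L.~Glasser, J.~Boersma, Exact values for the cubic lattice Green functions, \emph{J. Phys. A} \textbf{33} (2000), 5017.
\bibitem[HM97]{HM} C.~S.~Hellberg, E.~Manousakis, Phase separation at all interaction strengths in the $t$--$J$ model, \emph{Phys. Rev. Lett.} \textbf{78} (1997), 4609.
\bibitem[IL88]{IL} L.~B.~Ioffe, A.~I.~Larkin, Two-dimensional Hubbard model with strong electron repulsion, \emph{Phys. Rev. B} \textbf{37} (1988), 5730.
\bibitem[LY83]{LY} P.~Li, S.-T.~Yau, On the Schr\"odinger equation and the eigenvalue problem, \emph{Commun. Math. Phys.} \textbf{88} (1983), 309.
\bibitem[Lie73]{Lie73} E.~H.~Lieb, The classical limit of quantum spin systems, \emph{Commun. Math. Phys.} \textbf{31} (1973), 327.
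\bibitem[Lie93]{Lie} E.~H.~Lieb, The Hubbard model: some rigorous results and open problems, arXiv:cond-mat/9311033.
\bibitem[LS13]{LS} D.~Lundholm, J.~P.~Solovej, Hardy and Lieb--Thirring inequalities for anyons, \emph{Commun. Math. Phys.} \textbf{322} (2013), 883.
\bibitem[Nag66]{Nag} Y.~Nagaoka, Ferromagnetism in a narrow, almost half-filled $s$ band, \emph{Phys. Rev.} \textbf{147} (1966), 392.
\bibitem[PLR92]{PLR} W.~O.~Putikka, M.~U.~Luchini, T.~M.~Rice, Aspects of the phase diagram of the two-dimensional $t$--$J$ model, \emph{Phys. Rev. Lett.} \textbf{68} (1992), 538.
\bibitem[Tas89]{Tas} H.~Tasaki, Extension of Nagaoka's theorem on the large-$U$ Hubbard model, \emph{Phys. Rev. B} \textbf{40} (1989), 9192.
\bibitem[Uel04]{Uel} D.~Ueltschi, Segregation in the asymmetric Hubbard model, \emph{J. Stat. Phys.} \textbf{116} (2004), 681.
\bibitem[Vis74]{Vis} P.~B.~Visscher, Phase separation instability in the Hubbard model, \emph{Phys. Rev. B} \textbf{10} (1974), 943.
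\end{thebibliography}

\end{document}
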